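\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\N}{\mathbf N}
\newcommand{\co}{\mathcal O}
\newcommand{\cl}{\mathcal L}
\newcommand{\ce}{\mathcal E}
\newcommand{\cx}{\mathcal X}
\newcommand{\cm}{\mathcal M}
\newcommand{\gp}{\mathfrak P}
\newcommand{\gq}{\mathfrak Q}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gd}{\mathfrak d}
\newcommand{\p}{\mathfrak p}
\newcommand{\bT}{\mathbf T}
\newcommand{\bV}{\mathbf V}
\newcommand{\Hecke}{\mathbb T}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
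\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\diag}{diag}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigThm}{Theorem}
\renewcommand{\theBigThm}{\Alph{BigThm}}

\title{The Heegner point main conjecture over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Howard proved one divisibility, away from $p$, in Perrin-Riou's main conjecture for Heegner points on the abelian variety attached to a Hilbert modular form, and conjectured that it is an equality. We prove the equality, integrally and for the anticyclotomic tower attached to any set of primes above $p$. The prime $p\ge5$ is assumed unramified and ordinary with large Galois image, and finitely many CM extensions of each totally real field are excluded.
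\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $g$, and let $E/F$ be a CM extension with quadratic character $\epsilon$ and relative discriminant $D$. Fix a Hilbert newform $\phi$ over $F$ of parallel weight $2$, trivial central character and level $N$, with Hecke eigenvalues $a_v$. Suppose that $(N,D)=1$ and $\epsilon(N)=(-1)^{g-1}$. Then $\phi$ determines an isogeny class of quotients of the Jacobian of a Shimura curve. Choose a member $A_{/F}$ on which the integers of the Hecke field act, and a prime $\gp\mid p$ of that field. Write $\co$ for the completed ring of integers, $T$ for the $\gp$-adic Tate module of $A$, and $\rho:G_F\to\GL_2(\co)$ for the action on $T$. Our hypotheses are the following.
\begin{enumerate}
\item The prime $p$ is at least $5$, unramified in $E$, and prime to $N$.
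\item We have $a_\p\in\co^\times$ for every prime $\p\mid p$ of $F$.
\item In a suitable basis, $\rho(G_F)$ contains $\GL_2(\Z_p)$.
\item Some odd prime $v_0$ of $F$, unramified over $\Q$, ramifies in $E$.
\end{enumerate}
If $\phi$ has no complex multiplication, (3) holds for all but finitely many $\gp$ \cite[Appendix B]{Ne2}. For a given $F$, condition (4) holds for all but finitely many $E$.

\renewcommand{\labelenumi}{(\alph{enumi})}

Let $P$ be any nonempty set of primes of $F$ above $p$; the same letter denotes their product. Write $E[c]$ for the ring class field of conductor $c$. Let $\Gamma=\Gal(E_\infty/E)$ be the maximal torsion-free quotient of $\Gal(E[P^\infty]/E)$, a free $\Z_p$-module of rank $\sum_{\p\in P}[F_\p:\Q_p]$, and put $\Lambda=\co[[\Gamma]]$. From the compact and discrete $\gp$-power Selmer groups over the finite subextensions $K$ of $E_\infty/E$ we form
$$S_\infty=\varprojlim S_\gp(A_{/K}),\qquad X=\Hom\big(\varinjlim\mathrm{Sel}_{\gp^\infty}(A_{/K}),\Q_p/\Z_p\big).$$
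The Heegner points of $P$-power conductor give a class $\kappa\in S_\infty$, normalized in Section \ref{points}.

\begin{BigThm}\label{A}
Assume {\rm(1)--(4)}. Then
\begin{enumerate}
\item $S_\infty$ is torsion-free of rank one over $\Lambda$, and $X$ has rank one,
\item $\ch(X_\tors)=\ch(S_\infty/\Lambda\kappa)^2$ as ideals of $\Lambda$,
\item these ideals are not divisible by $\gp\Lambda$.
\end{enumerate}
\end{BigThm}

Descent to $E$ gives a converse to the theorems of Gross--Zagier and Kolyvagin.

\begin{BigThm}\label{B}
Assume {\rm(1)--(4)}, and suppose that $\mathrm{Sel}_{\gp^\infty}(A_{/E})$ has $\co$-corank one. Then the norm to $E$ of the Heegner point of conductor $1$ has infinite order, and $L(\phi/E,s)$ has a simple zero at $s=1$.
\end{BigThm}

Theorem \ref{A} is the conjecture of Perrin-Riou \cite{PR} with $\Q$ replaced by $F$. The closest earlier result is Theorem B of Howard \cite{Ho2}. Howard assumes, among other things, that $F$ has one prime above $p$, that $p$ is prime to the class number of $E$, that $\rho(G_E)$ is as large as possible, and that some Heegner point in the tower has infinite order. The last condition is addressed in \cite{CV2}. He shows that $X_\tors$ is pseudo-isomorphic to $M\oplus M\oplus M_\gp$, where $M_\gp$ is supported at $\gp\Lambda$ and $\ch(M)$ divides $\ch(S_\infty/H_\infty)$ for his module $H_\infty$ of Heegner points. He conjectures equality up to powers of $\gp\Lambda$, and expects the restriction to one prime above $p$ to be unnecessary. Since $H_\infty$ contains a nonzero $\co$-multiple of $\kappa$, Theorem \ref{A} turns his divisibility into the conjectured equality. It also shows that $M_\gp$ is pseudo-null. Two cases of his conjecture are not reached: $p=3$, and the finitely many $E$ which fail (4). Condition (4) is imposed in order to apply a theorem of Wan \cite{Wan1}.

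For $F=\Q$ the equality is known under various hypotheses \cite{Wan2,BCK,Sw,BLV,BCS}. Over totally real fields, Fouquet \cite{Fo} extended Howard's divisibility to Hida families, Longo \cite{Lo} and Wang \cite{Wang} treated the corresponding divisibility for root number $+1$, and \cite{MMZ} studies the tower when the Shafarevich--Tate group over $E$ has trivial $\gp$-part. We know of no earlier proof of the opposite divisibility for Heegner points over a general $F$.

Section 1 shows that $\kappa$ is not divisible by $\gp$, by adapting the arguments of Cornut \cite{Co} and Vatsal \cite{Va}; see also \cite{Hu}. Section 2 bounds $X_\tors$ from above by the Kolyvagin system method of \cite{MR,Ho1}. Using Sweeting's ultraprimes \cite{Sw}, we run this method directly over each height-one localization of $\Lambda$. Section 3 bounds $X_\tors$ from below. As in \cite{WZ,BCK} we raise the level to change the root number, and as in \cite{Sw} we do so with a sequence of newforms converging to $\phi$. Wan's theorem does not apply to these forms over $E$, but it does after a real quadratic base change, and the upper bound then separates the two resulting factors. This use of base change is taken from Burungale, Castella and Skinner \cite{BCS}. The zeta elements on which their proof relies are not needed here.

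\medskip

We use the following notation. The ring $\co$ has uniformizer $\varpi$, residue field $\F$ and fraction field $\Phi$, and $V=T\otimes\Phi$. The absolute norm is $\N$, Frobenius elements are arithmetic, and $\tau\in G_F$ is a complex conjugation. The image of $\sigma\in G_E$ in $\Gamma\subset\Lambda^\times$ is $[\sigma]$, and $\iota$ is the involution $[\sigma]\mapsto[\sigma]^{-1}$. For $\p\mid p$ there is an exact sequence $0\to T^+\to T\to T^-\to0$ of $G_{F_\p}$-modules, where $T^-$ is unramified of rank one and Frobenius acts on it by the unit root $\alpha_\p$ of $x^2-a_\p x+\N\p$. By the Weil bounds, $\alpha_\p$ is not a root of unity.

\section{Heegner points and their reductions}

In this section we construct $\kappa$ and one quadratic twist of it, and prove that both are nonzero modulo $\varpi$.

\subsection{An auxiliary quadratic extension}

\begin{Lem}\label{aux}
There is a totally real quadratic extension $F'/F$, with character $\eta$, such that the following hold for $E'=EF'$.
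\begin{enumerate}
\item The primes dividing $Np$ are inert in $F'$.
\item Every prime of $F'$ which divides $Np$ or is ramified over $\Q$ splits in $E'$, and the primes above $v_0$ ramify in $E'$.
\item The conductor of the ring class character $\eta|_{G_E}$ is a prime $\gd\nmid2NpD$, split in $E$, with $\N\gd\not\equiv-1\pmod p$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $S$ be the set of primes of $F$ dividing $2Np\cdot\mathrm{disc}(E)$. For $v\in S\smallsetminus\{v_0\}$ choose $\beta_v$ so that $F_v(\sqrt{\beta_v})$ is $E_v$ if $v\mid D$, and is the unramified quadratic extension otherwise. As $\epsilon_{v_0}$ is ramified, there is a unit $\beta_{v_0}$ with $\prod_{v\in S}\epsilon_v(\beta_v)=1$. Dirichlet's theorem for ray classes gives a totally positive $\beta\in F$, close to each $\beta_v$, whose divisor away from $S$ is a single prime $\gd$. Multiplying one $\beta_\p$ by the square of a unit changes $\N\gd$ modulo $p$ by an arbitrary nonzero square, so we may assume $\N\gd\not\equiv-1$. The product formula gives $\epsilon(\gd)=1$. Take $F'=F(\sqrt\beta)$, which is unramified at the odd prime $v_0$.
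\end{proof}

Let $\Sigma$ be the set of primes of $F$ dividing $Np\gd\cdot\mathrm{disc}(E)$. The letter $\nu$ always denotes $1$ or $\eta$, and $\gd_\nu$ is $1$ or $\gd$ accordingly. Put $\bT_\nu=T\otimes\nu\otimes\Lambda$, where $\sigma\in G_E$ acts on $\Lambda$ by $[\sigma]^{-1}$.

Each quadratic subextension of $E'/F$ ramifies at $v_0$ or at $\gd$. Hence $E'$ is linearly disjoint from the field cut out by $\rho$. Since $\SL_2(\Z_p)$ is perfect, it lies in $\rho(G_K)$ for every solvable extension $K/F$. In particular:
\begin{equation}\label{noneis}
\parbox{10.5cm}{in every finite abelian extension of $F$, infinitely many primes $w$ split completely and satisfy $a_w\not\equiv\N w+1\pmod\varpi$.}
\end{equation}

\subsection{Heegner points on Shimura curves}\label{points}

We recall the construction in \cite[\S1.2]{Ho2}. Let $B\supset E$ be the quaternion algebra over $F$ ramified at all infinite places but one, and at the primes inert in $E$ which divide $N$ to odd order. Let $\mathcal R\supset\co_E$ be the order of discriminant $N$ defined there. Let $\cx_{/F}$ be the Shimura curve of level $\hat F^\times\hat{\mathcal R}^\times$, and $J$ its Jacobian.

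Each $b\in\hat B^\times$ gives a CM point $x(b)$, which the Artin symbol of $t\in\hat E^\times$ sends to $x(tb)$. For $c$ prime to $ND$ there are elements $b_c$, multiplicative in coprime ideals, such that $x(b_c)$ has conductor $c$. The elements $b_{v^j}$ define a path $o_0,o_1,\dots$ without backtracking in the tree of $\mathrm{PGL}_2(F_v)$, and $b_{v^j}^{-1}b_{v^{j+1}}$ is independent of $j\ge1$.

Choose a Hecke equivariant $\pi\in\Hom_F(J,A)\otimes\co$ which maps $T_pJ\otimes\co$ onto $T$. This is possible because $T/\varpi T$ is irreducible. Choose $w$ as in (\ref{noneis}) for the narrow Hilbert class field. Then $T_w-\N w-1$ takes any divisor to one of degree zero on each geometric component, so
$$y=(a_w-\N w-1)^{-1}\,\pi\circ(T_w-\N w-1)$$
extends $\pi$ to a Hecke and Galois equivariant map $\mathrm{Pic}(\cx_{\bar F})\to A(\bar F)\otimes\co$. Put $y(c)=y(x(b_c))$. The points used in \cite{Ho2} are a fixed nonzero multiple of these.

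For $c$ divisible by $P$, put $\alpha(c)=\prod_{\p\in P}\alpha_\p^{\ord_\p c}$ and
$$z(c)=\alpha(c)^{-1}\sum_{e\mid P}\Big(\prod_{\p\mid e}(-\alpha_\p^{-1})\Big)\,y(c/e).$$
The order of conductor $c$ has unit group $\co_F^\times$, because $p$ is unramified in $E$. The norm relations of \cite[\S1.2]{Ho2} therefore show that $z(c\p)$ has norm $z(c)$ for $\p\in P$. Kummer theory and Shapiro's lemma now define
\begin{equation}\label{kappa}
\kappa_\nu=\varprojlim_j\sum_{\sigma\in\Gal(E[\gd_\nu P^j]/E)}\nu(\sigma)\,\sigma z(\gd_\nu P^j)\otimes[\sigma]^{-1}\ \in H^1(E,\bT_\nu).
\end{equation}
The class $\kappa$ of the Introduction is $\kappa_1$.

\subsection{Reduction at admissible primes}

Fix $\zeta\in\Z_p^\times$ of order $p-1$. In the spirit of \cite{BD}, call a prime $\ell\notin\Sigma$ \emph{$n$-admissible} if it is inert in $E$ and in $F'$, and $\rho(\Fr_\ell)$ is conjugate to $\diag(\zeta,1)$ modulo $\varpi^n$. Let $k_\ell$ be the residue field of $E$ at $\ell$. As $\zeta^2\not\equiv1$, we can identify
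$$A(k_\ell)\otimes\co/\varpi^n=T/(\Fr_\ell^2-1,\varpi^n)T\cong\co/\varpi^n.$$

Let $B'$ be the totally definite quaternion algebra whose finite ramification is that of $B$ together with $\ell$. Let $\mathcal R'$ agree with $\mathcal R$ away from $\ell$ and be maximal at $\ell$. The curve $\cx$ has good reduction at $\ell$. Its supersingular points are rational over $k_\ell$ and are identified, compatibly with Hecke operators, with
$$\mathcal S_\ell=B'^\times\backslash\hat B'^\times/\hat F^\times\hat{\mathcal R}'^\times.$$
For a suitable embedding $E\subset B'$, and $c$ prime to $\ell$, the point $x(tb_c)$ reduces to the class of $tb_c$. See \cite[\S11]{Ca1} and \cite[\S3]{CV1}.

Thus $y$ induces a function $\psi_\ell:\mathcal S_\ell\to\co/\varpi^n$ with Hecke eigenvalues $a_v$. For any ordinary eigenfunction $\psi$ on $\hat B'^\times$, define $\theta_\nu(\psi)$ by the formula (\ref{kappa}), with $y(x(tb_c))$ replaced by $\psi(tb_c)$ and with the unit roots belonging to $\psi$. The prime of $E$ above $\ell$ splits completely in $E[\gd P^\infty]$, so we obtain the reciprocity law of Bertolini and Darmon:
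\begin{equation}\label{rec}
\loc_\ell\kappa_\nu=\theta_\nu(\psi_\ell)\quad\text{in}\quad H^1_\unr(E_\ell,\bT_\nu/\varpi^n)\cong\Lambda/\varpi^n.
\end{equation}

The argument for the next statement goes back to Ihara and Ribet.

\begin{Prop}\label{ihara}
The function $\psi_\ell$ is nonzero modulo $\varpi$.
\end{Prop}

\begin{proof}
By class field theory the map $y:\mathrm{Pic}(\cx_{k_\ell})\to\F$ defines an \'etale $\F$-torsor $\mathcal Y$ over $\cx_{k_\ell}$. The map $J(k_\ell)\otimes\co\to A(k_\ell)\otimes\co$ is onto, as both groups are Frobenius coinvariants of Tate modules. So the geometric class $\xi$ of $\mathcal Y$ is nonzero. It has Hecke eigenvalues $a_v$. Suppose that $\psi_\ell\equiv0$. Then every supersingular point splits in $\mathcal Y$.

Let $\cx_K\to\cx$ be a Galois cover with sufficiently small level $K$, maximal at $\ell$. Let $f_1,f_2:\cx_{K_0(\ell)}\to\cx_K\to\cx$ come from the two degeneracy maps. The special fibre of $\cx_{K_0(\ell)}$ consists of two copies $Z_1,Z_2$ of that of $\cx_K$, crossing at the supersingular points. If $\Fr$ is the $\N\ell$-power Frobenius of $\cx$, then $f_2=\Fr\circ f_1$ on $Z_1$ and $f_1=\Fr\circ f_2$ on $Z_2$ \cite{Ca1,Ja}.

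Put $\mathcal Y'=\Fr^*\mathcal Y$. On $Z_2$ the torsors $f_1^*\mathcal Y$ and $f_2^*\mathcal Y'$ are equal. On $Z_1$ they are identified by the Frobenius isomorphism $\mathcal Y\cong\Fr^{2*}\mathcal Y$. At a crossing point the two identifications differ by the action of Frobenius on a supersingular fibre of $\mathcal Y$, which is trivial. They therefore glue, and $f_1^*\xi=f_2^*\Fr^*\xi$. By specialization this relation also holds on the geometric generic fibre.

Ihara's lemma asserts that $H^1(\cx_K,\F)^2\to H^1(\cx_{K_0(\ell)},\F)$ is injective after localization at the maximal ideal of $\phi$. Under (1) and (3) this is \cite[Theorem 1.1]{MS}, or Ihara's original lemma if $B=M_2(\Q)$. So $\xi$ dies on $\cx_K$. By the Hochschild--Serre sequence it comes from $H^1(\Gal(\cx_K/\cx),H^0(\cx_K,\F))$. On this group $T_w$ acts by $\N w+1$ for all $w$ split in some abelian extension, contradicting (\ref{noneis}).
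\end{proof}

\subsection{Nonvanishing modulo $\varpi$}

Call a smooth function $f:B'^\times\backslash\hat B'^\times/\hat F^\times\to\F$ a \emph{$\phi$-form} if $T_wf=a_wf$ for all but finitely many $w$. By (\ref{noneis}), a nonzero $\phi$-form does not factor through the reduced norm. By strong approximation, it is not invariant under $\SL_2(F_v)$ for any $v\nmid N\ell$. In particular,
\begin{equation}\label{adjacent}
\parbox{10.5cm}{no nonzero $\phi$-form is fixed by the stabilizers of two adjacent vertices of the tree at $v$.}
\end{equation}
If $f$ is fixed by the stabilizer of $o_0$, any formal sum $c$ of vertices gives a $\phi$-form $cf$, by right translation.

\begin{Prop}\label{mu}
If $\ell$ is $1$-admissible, then $\theta_\nu(\psi_\ell)\ne0$ in $\Lambda/\varpi$. Hence the image of $\kappa_\nu$ in $H^1(E,\bT_\nu/\varpi)$ is not $\Lambda/\varpi$-torsion.
\end{Prop}

\begin{proof}
Write $\Gal(E[\gd_\nu P^\infty]/E)=\hat E^\times/E^\times\hat F^\times\prod U_v$. Here $U_v=1$ for $v\in P$, and otherwise $U_v$ is the local unit group of the order of conductor $\gd_\nu$. Let $\Delta$ be the torsion subgroup; the quotient by $\Delta$ is $\Gamma$. Fix $\p\in P$, and let $\Delta_1\subset\Delta$ consist of the classes of ideles with trivial $\p$-component. Since $E^\times\cap F_\p^\times=F^\times$, we have $\Delta_1=\prod_{v\ne\p}\Delta_v$, where $\Delta_v$ is the torsion subgroup of $E_v^\times/F_v^\times U_v$. This is trivial unless $v\mid D\gd_\nu P$.

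Choose $i\ge2$ so that $\Delta$ injects into $\Gal(E[\gd_\nu P^i]/E)$. Define formal sums of vertices by $c_\p=o_0-\alpha_\p^{-1}b_{\p^2}^{-1}b_\p o_0$ and, for $v\ne\p$,
$$c_v=\sum_{\sigma\in\Delta_v}\nu(\sigma)\,\sigma\cdot\begin{cases}o_0&\text{if }v\mid D,\\ o_1&\text{if }v\mid\gd_\nu,\\ o_i-\alpha_v^{-1}o_{i-1}&\text{if }v\in P.\end{cases}$$
We claim that $\psi=(\prod c_v)\psi_\ell$ is nonzero. It suffices to show that $c_vf\ne0$ for every nonzero $\phi$-form $f$ which is spherical at $v$ with $T_vf=a_vf$.

For $v=\p$ or $v\mid D$, the support of $c_v$ is a pair of adjacent vertices, and (\ref{adjacent}) applies. For $v=\gd$, the sum $c_v$ is a nonzero element of the space of degree zero sums of neighbours of $o_0$. This space is the Steinberg representation of $\GL_2(\co_F/\gd)$, which is irreducible because $p\nmid\N\gd+1$. If $c_vf=0$, the translate of $f$ by a neighbour of $o_0$ is thus independent of the neighbour, again contradicting (\ref{adjacent}).

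Finally let $v\in P\smallsetminus\{\p\}$. The representation generated by $f$ is a quotient of $\mathcal U=\F[\text{vertices}]/(T_v-a_v)$. As $a_v\ne0$, every proper quotient of $\mathcal U$ has dimension at most one \cite{BL}. So $f$ generates a copy of $\mathcal U$. If $c_v=(T_v-a_v)c'$, then $c'$ is supported within distance $i-1$ of $o_0$, and $c_v$ is constant on the outward neighbours of $o_{i-1}$. But the vertices $\sigma o_1$ with $\sigma\in\Delta_v$ are distinct, so exactly one of those neighbours occurs in $c_v$. This proves the claim.

Let $\mathfrak R\ni1$ be a set of ideles representing $\Delta/\Delta_1$. If $\theta_\nu(\psi_\ell)=0$, its coefficients at finite levels give
\begin{equation}\label{sum}
\sum_{r\in\mathfrak R}\nu(r)\,\psi(rtb_{\p^j})=0\qquad\text{for all }t\in\hat E^\times,\ j\ge i.
\end{equation}
Let $H$ be a compact open subgroup fixing $\psi$, and let $\mathcal S=B'^\times\backslash\hat B'^\times/H$. Consider the reduced norm $\mathrm{nr}:\mathcal S\to F_+^\times\backslash\hat F^\times/\mathrm{nr}(H)$. The elements of $\mathfrak R$ are distinct modulo the $\p$-rational elements of $\Gal(E^{\mathrm{ab}}/E)$, that is, the symbols of ideles with $\p$-component in $E^\times F_\p^\times$. Under this condition, \cite[Corollary 2.10]{CV1} states that for $j\gg0$ the set of tuples $(rtb_{\p^j})_{r\in\mathfrak R}$ is a union of fibres of $\mathrm{nr}^{\mathfrak R}$ in $\mathcal S^{\mathfrak R}$.

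Fix such a $j$ and vary the coordinate $r=1$ in (\ref{sum}). We find that the restriction of $\psi$ to $\Omega=\{b:\epsilon(\mathrm{nr}\,b)=\epsilon(\p)^j\}$ factors through the reduced norm. By (\ref{noneis}) this restriction is zero. For a further $1$-admissible prime $w$, the operator $T_w$ exchanges $\Omega$ with its complement, and $a_w\ne0$ in $\F$. So $\psi=0$, a contradiction. The last assertion follows from (\ref{rec}).
\end{proof}

\section{Bounding the Selmer group}

In this section we bound $X_\tors$ from above at every height-one prime $\gq$ of $\Lambda$. Put $R=\Lambda_\gq$, with residue field $k$. For a nonzero element $e$ of a free $R$-module, $\ind(e)$ is the exponent of the largest power of $\gq$ dividing $e$.

Shapiro's lemma lets us replace $\bT_\nu$ by the $G_F$-module $\bV_\nu=\mathrm{Ind}_{E/F}\bT_\nu$. This is the tensor product of a symplectic and a dihedral representation, so it carries a perfect alternating pairing with values in $\Lambda(1)$. If $\Gamma$ acts nontrivially on $k$, then $\bV_\nu\otimes k$ is absolutely irreducible. Otherwise $\Gamma\cong\Z_p$ and $\gq$ is the augmentation ideal, and we call $\gq$ \emph{exceptional}. In that case $\bV_\nu\otimes k$ is the orthogonal sum of the twists of $V$ by $\nu$ and $\nu\epsilon$. We write $\ad$ for the trace zero endomorphisms of $V$.

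\subsection{Limits of Galois cohomology}\label{limits}

What follows is a form of the patched cohomology of \cite{Sw}. Fix a nonprincipal ultrafilter on the positive integers. The words ``limit'' and ``almost all $n$'' refer to it, so every sequence in a compact Hausdorff space has a limit.

Let $L$ be the compositum of $E'E_\infty$ with the field cut out by $\rho$. Write it as an increasing union of finite Galois extensions $L_n/F$, where $L_n$ contains $E'$ and trivializes $T/p^nT$. An \emph{ultraprime of type} $\sigma\in G_F$ is a sequence $\ell=(\ell_n)$ of primes outside $\Sigma$, with chosen Frobenius elements in $G_F$ such that $\Fr_{\ell_n}=\sigma$ on $L_n$. Let $m$ be a finite set of termwise distinct ultraprimes. Put $\Sigma_n=\Sigma\cup\{\ell_n:\ell\in m\}$, and let $G_n$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma_n$ and infinity.

Let $\mathcal A$ be $\Lambda$ or $\co$, with maximal ideal $\gm$. Let $W$ be a free $\mathcal A$-module of finite rank with a continuous action of $\Gal(L/F)$, such that the residual representations of $W$ and $W^*(1)$ have no invariants. There is an exact triangle of perfect complexes
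$$\RG_c(G_n,W)\to\RG(G_n,W)\to\bigoplus_{v\in\Sigma_n}\RG(F_v,W).$$
Poitou--Tate duality identifies it, up to shift and rotation, with the $\mathcal A$-dual of the triangle for $W^*(1)$ \cite[Chapter 5]{Ne1}.

Represent each term by a minimal complex of free modules. The ranks are dimensions of cohomology groups with residual coefficients, and so are bounded independently of $n$. The differentials, maps and homotopies are then matrices of bounded size over a compact ring, and we pass to their limits. A limit of quasi-isomorphisms is a quasi-isomorphism, as one checks modulo $\gm$. We obtain a triangle with the same duality and the same Euler characteristics. After tensoring it with an $\mathcal A$-module $U$, denote the cohomology of its terms by $H^i_{c,m}(W\otimes U)$, $H^i_m(W\otimes U)$ and $H^i_v(W\otimes U)$ for $v\in\Sigma\cup m$. The construction gives the following.
\begin{enumerate}
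\item If $U$ is finitely generated, a class in $H^1_m(W\otimes U)$ is given by classes $c_n\in H^1(G_n,W\otimes U/\gm^{j(n)}U)$ with $j(n)\to\infty$. Two sequences give the same class if, for each $j$, they agree modulo $\gm^j$ for almost all $n$.
\item The global complexes lie in degrees $1$ and $2$, so that
$$\Hom_{\mathcal A}(H^2_{c,m}(W^*(1)),U)=H^1_m(W\otimes U).$$
The maps $H^1_v\to H^2_{c,m}$ are adjoint to localization.
\item For $v\in\Sigma$ the groups $H^i_v$ are the usual local cohomology. For $\ell$ of type $\sigma$, the group $H^1_\ell(W)$ is an extension of $W(-1)^{\sigma=1}$ by the unramified part $H^1_{\ell,\unr}(W)=W/(\sigma-1)W$.
\item If $\ell\notin m$, then $H^1_m$ is the part of $H^1_{m\ell}$ unramified at $\ell$, and $H^2_{c,m}$ is the quotient of $H^2_{c,m\ell}$ by the image of $H^1_{\ell,\unr}$.
\end{enumerate}

\begin{Lem}\label{cheb}
For $i=1,2$ let $W_i$ be $\ad$, $\ad(1)$, or an irreducible summand of some $\bV_\nu\otimes k$, and let $c_i\in H^1_m(W_i)$ be nonzero. Suppose that $W_i/(\sigma-1)W_i\ne0$. Then there is an ultraprime $\ell\notin m$ of type $\sigma$ at which both classes have nonzero localization. If $W_1=W_2=\bV_\nu\otimes k$, $\sigma=\tau$, and $c_1,c_2$ are linearly independent, then their localizations can be made linearly independent.
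\end{Lem}

\begin{proof}
First, $H^1(\Gal(L/F),W_i)=0$. For a summand of $\bV_\nu\otimes k$ this holds because a central element acts by $-1$. For the other two cases consider the normal subgroup $\Gal(L/E'E_\infty(\mu_{p^\infty}))$. Its Lie algebra lies between $\mathfrak{sl}_2(\Q_p)$ and $\mathfrak{sl}_2(\Phi)$, so it is $\mathfrak{sl}_2$ of an intermediate field. This algebra is semisimple and has no invariants in $W_i$. The vanishing follows from the theorems of Whitehead and Lazard.

After clearing denominators, (a) lets us evaluate a cocycle on any sequence of elements of $G_F$ by taking a limit. On $\mathcal H=\prod_nG_L$ a class gives a $G_F$-equivariant homomorphism. If this is zero then, for each $j$, the $n$th cocycle vanishes on $G_L$ modulo $\gm^j$ for almost all $n$. The class then comes from $H^1(\Gal(L/F),W_i)$ and is zero. By absolute irreducibility, for any subspace $C\subset H^1_m(W_i)$ the evaluations at elements of $\mathcal H$ span $\Hom(C,W_i)$.

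Given $h\in\mathcal H$, Chebotarev's theorem provides $\ell$ of type $\sigma$ for which $\loc_\ell c_i$ is the image of $c_i(\sigma)+c_i(h)$ in $W_i/(\sigma-1)W_i$. This is a nonconstant affine function of $h$. Its zeros lie in a coset of a subgroup of index at least $p$, and two such cosets cannot cover $\mathcal H$.

In the last case $W_1/(\tau-1)W_1$ is a plane, in which $c_i(\tau)$ has image zero. The determinant of the two localizations is a nonzero quadratic form on $\Hom(kc_1+kc_2,W_1)$. By polarization it cannot vanish on an additive subgroup which spans this space.
\end{proof}

\subsection{Selmer modules}\label{selmer}

Fix $\nu$ and drop it from $\bT$ and $\bV$. For a prime $w$ of $E$ above $\Sigma$, put
$$\cl_w=\begin{cases}H^1(E_w,\bT)&\text{if }w\nmid p,\\ \ker\big(H^1(E_w,\bT)\to H^1(I_w,\bT^-)\big)&\text{if }w\mid p,\end{cases}$$
where $I_w$ is the inertia group, and put $\cl_v=\bigoplus_{w\mid v}\cl_w\subset H^1_v(\bV)$. At each finite layer the same formulas describe the Bloch--Kato condition, which is the Kummer image. So for $\nu=1$ and $m=\emptyset$, Shapiro's lemma and duality give
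$$S_\infty=\{c\in H^1_m(\bV):\loc_vc\in\cl_v\text{ for all }v\},\qquad X=H^2_{c,m}(\bV)\Big/\sum_v\mathrm{im}\,\cl_v.$$
The two possible conventions for the action of $\Lambda$ on $X$ are interchanged by $\tau$. By Section \ref{limits}(b), $S_\infty$ is torsion-free.

For $w\mid p$, let $\alpha_w$ be the eigenvalue of $\Fr_w$ on $T^-\otimes\nu$. Define
$$\ce_w=\begin{cases}\det\big(1-[\Fr_w]^{-1}\Fr_w\mid(T\otimes\nu)^{I_w}\big)&\text{if }w\nmid p,\\ (1-\alpha_w^{-1}[\Fr_w])(1-\alpha_w^{-1}[\Fr_w]^{-1})&\text{if }w\mid p,\ w\nmid P,\\ 1&\text{if }w\mid P,\end{cases}$$
and let $\ce(T\otimes\nu)\in\Lambda$ be the product over all $w$ above $\Sigma$. By the Weil bounds it is nonzero at the trivial character.

\begin{Lem}\label{local}
The module $\cl_v\otimes R$ is its own orthogonal complement, and so is its image in $H^1_v(\bV\otimes k)$. If $\gq\ne\varpi\Lambda$, then after localization at $\gq$
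\begin{align*}
\len\cl_w&=\ord_\gq\ce_w&&\text{for }w\nmid p,\\
\len\big(\cl_w/\mathrm{im}\,H^1(E_w,\bT^+)\big)+\len H^2(E_w,\bT^+)&\le\ord_\gq\ce_w&&\text{for }w\mid p.
\end{align*}
\end{Lem}

\begin{proof}
For $w\nmid p$ the local cohomology of $V\otimes\nu$ vanishes, so that of $\bT$ is torsion. After inverting $p$, the module $H^1(I_w,\bT)$ is free. So $\cl_w[1/p]$ is its unramified part, the cokernel of $\Fr_w-1$ on $\bT^{I_w}[1/p]$. This gives the first formula.

Let $w\mid P$. If $G_{E_w}$ acted trivially on $\bT^-\otimes k$, then $\gq$ would contain $\gamma-1$ for some $\gamma\ne1$ in $\Gamma$. It would therefore lie in the kernel of a character of finite order, and $\alpha_w$ would be a root of unity. So $H^0(E_w,\bT^-\otimes k)=0$. Hence $H^1(E_w,\bT^-)_\gq$ is torsion-free and, by duality, $H^2(E_w,\bT^+)_\gq=0$.

Let $w\mid p$ with $w\nmid P$. Then $H^1(I_w,\bT^-)=\Hom(I_w,\Lambda)$ is torsion-free, so the torsion of $H^1(E_w,\bT^-)$ is its unramified part $\Lambda/(\alpha_w[\Fr_w]^{-1}-1)$. Duality gives $H^2(E_w,\bT^+)=\Lambda/(\alpha_w^{-1}[\Fr_w]^{-1}-1)$.

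In both cases $\cl_w\otimes R$ is the preimage of the torsion of $H^1(E_w,\bT^-)_\gq$, and the inequality follows. Moreover, for every $v$ the module $\cl_v\otimes R$ is saturated and spans a Lagrangian subspace over the fraction field, namely $0$ or the span of $H^1_v(\bV^+)$. So it is its own complement. Its image over $k$ is isotropic. That image has half the total dimension, because the torsion submodules of $H^1_v$ and $H^2_v$ over $R$ are dual to each other.
\end{proof}

If $\ell$ has type $\tau$, then $H^1_\ell(\bV)=H^1_{\ell,\unr}\oplus H^1_{\ell,\mathrm{tr}}$. The transverse summand is the limit of the groups of classes modulo $p^n$ which die over the completion of $E[\ell_nP]$. Both summands are free of rank two and isotropic \cite[\S\S1.2--1.3]{MR}. For a set $m$ of such ultraprimes put $\cl_\ell=H^1_{\ell,\mathrm{tr}}$ for $\ell\in m$, and define
$$X(m)=\Big(H^2_{c,m}(\bV)\Big/\sum_{v\in\Sigma\cup m}\mathrm{im}\,\cl_v\Big)\otimes R,$$
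$$H(m)=\Hom_R(X(m),R),\qquad\bar H(m)=\Hom_R(X(m),k).$$
By Lemma \ref{local}, $H(m)\subset H^1_m(\bV\otimes R)$ and $\bar H(m)\subset H^1_m(\bV\otimes k)$ are the Selmer modules defined by the $\cl_v$ and their images. Let $x(m)$ be the length of the torsion of $X(m)$.

Let $\ell$ be an ultraprime whose type acts on $T$ with finite order prime to $p$ and is nontrivial on $E$; then $H^1_\ell(\bV)$ is free. If $\ell\notin m$, take $\cl_\ell=H^1_{\ell,\unr}$. Replacing $\cl_\ell$ by all of $H^1_\ell$ gives a larger Selmer module $H^\ell(m)$ and a quotient $X^\ell(m)$ of $X(m)$. The long exact sequence of the triangle gives
\begin{equation}\label{PT}
0\to H(m)\to H^\ell(m)\xrightarrow{\ \partial\ }(H^1_\ell/\cl_\ell)\otimes R\to X(m)\to X^\ell(m)\to0.
\end{equation}

\begin{Lem}\label{length}
Suppose that $H(m)=Re$ and $\loc_\ell e\ne0$. Then $X^\ell(m)$ is torsion, the cokernel $C$ of $\partial$ has rank one, and
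$$x(m)=\len X^\ell(m)+\len C_\tors-\ind(\loc_\ell e).$$
\end{Lem}

\begin{proof}
The free quotient of $X(m)$ is $\Hom(H(m),R)\cong R$. The map to it from $(H^1_\ell/\cl_\ell)\otimes R$ is dual to $\loc_\ell$, so its cokernel $C'$ has length $\ind(\loc_\ell e)$. Now (\ref{PT}) gives an exact sequence $0\to C_\tors\to X(m)_\tors\to X^\ell(m)\to C'\to0$.
\end{proof}

\subsection{The Kolyvagin system bound}

\begin{Prop}\label{KS}
There are classes $\kappa(m)\in H(m)$, indexed by the finite sets of ultraprimes of type $\tau$, with $\kappa(\emptyset)=\kappa_\nu$. For $\ell\notin m$, some $\Lambda$-linear isomorphism $H^1_{\ell,\unr}\cong H^1_{\ell,\mathrm{tr}}$ takes $\loc_\ell\kappa(m)$ to $\loc_\ell\kappa(m\ell)$.
\end{Prop}

\begin{proof}
Put $m_n=\prod_{\ell\in m}\ell_n$ and $c=\gd_\nu P^j$. The group $\Gal(E[m_nc]/E[c])$ is a product of cyclic groups of orders $\N\ell_n+1$, and $p^n$ divides both $\N\ell_n+1$ and $a_{\ell_n}$. No nonzero point of $A[\gp]$ is defined over a ring class field. So Kolyvagin's derivative of the Kummer class of $z(m_nc)$ descends uniquely to $H^1(E[c],T/p^nT)$. These classes are compatible under corestriction as $j$ varies. As in (\ref{kappa}) they give a class in $H^1(G_n,\bV/p^n\bV)$, and $\kappa(m)$ is the limit over $n$.

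The derivative classes are transverse at the primes dividing $m_n$. Their localizations for $m$ and $m\ell$ correspond under an isomorphism between the unramified and transverse parts of $H^1(E_{\ell_n},T/p^nT)$ which depends only on $\ell_n$. These are the local computations of \cite[\S1.7]{Ho1} and \cite[\S2.3]{Ho2}. They apply over each $E[c]$, in which the prime of $E$ above $\ell_n$ splits completely.

The extension $E[m_nc]/E[c]$ is unramified above $p$. On inertia groups there, the derivative classes thus agree with Kummer classes, whose images with coefficients in $T^-/p^n$ vanish. So $\loc_w\kappa(m)\in\cl_w$ for $w\mid p$. At the other primes above $\Sigma$ there is no condition to check.
\end{proof}

\begin{Thm}\label{upper}
If $\kappa(m)\ne0$, then $H(m)$ has rank one and $x(m)\le2\ind\kappa(m)$.
\end{Thm}

\begin{proof}
Let $r=\dim_k\bar H(m)\ge1$. If $r=1$, then $X(m)$ is cyclic and not torsion, hence free, and we are done. Suppose $r\ge2$. Write $\kappa(m)$ as a multiple of a primitive $e\in H(m)$, whose image $\bar e\in\bar H(m)$ is nonzero. We choose $\ell$ of type $\tau$ with $\loc_\ell\bar e\ne0$ as follows.

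If $\gq$ is not exceptional, Lemma \ref{cheb} lets us also make $\bar H(m)\to H^1_{\ell,\unr}\otimes k$ surjective. By global reciprocity, a residual class satisfying the conditions away from $\ell$ is then unramified at $\ell$. So $\bar H(m\ell)$ is the kernel of this map and has dimension $r-2$.

If $\gq$ is exceptional, the two summands of $\bV\otimes k$ are the eigenspaces of the $\iota$-semilinear involution of $\bV$ coming from $\tau$. This involution preserves the local conditions, so $\bar H(m)=\bar H^+\oplus\bar H^-$. In each nonzero summand choose a nonzero class, equal to the component of $\bar e$ if that is nonzero, and apply Lemma \ref{cheb}. On passing to $m\ell$, each nonzero summand loses one dimension, by reciprocity as before, and a zero summand gains at most one. So either $r$ drops, or $r$ is unchanged and the number of zero summands drops.

By Proposition \ref{KS}, $\loc_\ell\kappa(m\ell)\ne0$. By induction $H(m\ell)=Re'$ and $x(m\ell)\le2\ind\kappa(m\ell)$. Lemma \ref{length} for $m\ell$ shows that $H^\ell(m\ell)=H^\ell(m)$ has rank two. As $e'$ is ramified at $\ell$, it follows that $H(m)=Re$.

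Let $s$ be the length of $H^\ell(m)/(Re+Re')$, and put $a=\ind(\loc_\ell e)$ and $a'=\ind(\loc_\ell e')$. The modules $C_\tors$ for $m$ and $m\ell$ have lengths $a'-s$ and $a-s$. Since $X^\ell(m)=X^\ell(m\ell)$, Lemma \ref{length} gives $x(m)-x(m\ell)=2(a'-a)$. Proposition \ref{KS} gives $\ind\kappa(m)+a=\ind\kappa(m\ell)+a'$. The inequality for $m$ follows.
\end{proof}

\section{The opposite divisibility}

Choose $\sigma_1\in G_F$, nontrivial on both $E$ and $F'$, with $\rho(\sigma_1)=\diag(\zeta,1)$. Choose $\sigma_2\in G_{E'}$ with $\rho(\sigma_2)=-\diag(\zeta,1)$. By Proposition \ref{mu}, and Lemma \ref{cheb} with $\gq=\varpi\Lambda$, there is an ultraprime $\ell$ of type $\sigma_1$ such that
$$\Theta_\nu=\loc_\ell\kappa_\nu\in H^1_{\ell,\unr}(\bV_\nu)\cong\Lambda$$
is nonzero for both $\nu$. We fix this $\ell$. Each $\ell_n$ is $n$-admissible, and $\Theta_\nu=\lim\theta_\nu(\psi_{\ell_n})$ by (\ref{rec}).

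\subsection{Raising the level}

We will approximate $\psi_{\ell_n}$ by eigenfunctions in characteristic zero. The first step is to kill a tangent space with an auxiliary prime, in the manner of Ramakrishna \cite{Ra}.

For an ultraprime of type $\sigma_1$ or $\sigma_2$, the local $H^1$ of $\ad$ is a plane. The functional $c\mapsto\mathrm{tr}(c(\Fr)\rho(\Fr))$ is nonzero on the unramified line, and we impose its kernel as local condition. At $v\in\Sigma$ we impose the Bloch--Kato condition $H^1_f$. For $v\nmid p$ this is all of $H^1(F_v,\ad)$, by purity. For $\p\mid p$ it is the kernel of the map to $H^1(I_\p,\ad/\ad^+)$, where $\ad^+=\Hom(V^-,V^+)$. Indeed $H^1_f$ lies in this kernel, and since $\alpha_\p^2\ne1$ both have dimension $[F_\p:\Q_p]+\dim H^0(F_\p,\ad)$. For a set $m$ of such ultraprimes, let $\mathrm{Sel}_m\subset H^1_m(\ad)$ be the resulting Selmer group.

\begin{Lem}\label{tangent}
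We have $\mathrm{Sel}_m=0$ either for $m=\{\ell\}$, or for $m=\{\ell,q\}$ with some $q$ of type $\sigma_2$.
\end{Lem}

\begin{proof}
Since $\rho$ is totally odd, the Greenberg--Wiles formula shows that $\mathrm{Sel}_m$ and its dual Selmer group in $H^1_m(\ad(1))$ have equal dimension. As $\phi$ has no complex multiplication, $\mathrm{Sel}_\emptyset=H^1_f(F,\ad)$ vanishes \cite{NT}. So $\dim\mathrm{Sel}_\ell\le1$.

If the dimension is one, use Lemma \ref{cheb} to choose $q$ at which generators of $\mathrm{Sel}_\ell$ and of its dual both have nonzero localization. By reciprocity with the dual generator, every class in $\mathrm{Sel}_{\ell q}$ is unramified at $q$, hence trivial there. It then lies in $\mathrm{Sel}_\ell$, and so is zero.
\end{proof}

Fix such an $m$. In the first case put $q_n=1$ and ignore all mention of $q$ below.

\begin{Lem}\label{hensel}
Let $\Hecke$ be a finite local $\co$-algebra and $\cm$ a finite $\Hecke$-module which is free over $\co$. Let $\lambda:\Hecke\to\co/\varpi^n$ be a map of $\co$-algebras, and let $\psi\in\cm$ be an eigenvector for $\lambda$ modulo $\varpi^n$. Suppose that $\Omega_{\Hecke/\co}\otimes_\lambda\co/\varpi^n$ has length $d<n/2$. Then $\cm$ contains an eigenvector congruent to $\psi$ modulo $\varpi^{n-d}$, with eigenvalues in $\co$ congruent to $\lambda$ modulo $\varpi^{n-d}$.
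\end{Lem}

\begin{proof}
Write $\Hecke=\co[[x_1,\dots,x_s]]/I$ with $\lambda(x_j)=0$. As $d<n$, there are $h_1,\dots,h_s\in I$ whose Jacobian determinant at $0$ has valuation $d$. Since $h_i(0)\equiv0\pmod{\varpi^n}$, Hensel's lemma gives a common zero $\xi\in(\varpi^{n-d}\co)^s$.

Write $h_i=\sum_jh_{ij}(x_j-\xi_j)$ and put $\delta=\det(h_{ij})$. By Cramer's rule $\delta(x_j-\xi_j)=0$ in $\Hecke$, so $\delta\psi$ is an eigenvector. The value $\delta(\xi)$ is the Jacobian determinant at $\xi$, so $\delta(0)$ has valuation $d$. As $\delta\psi\equiv\delta(0)\psi\pmod{\varpi^n}$, the vector $\delta(0)^{-1}\delta\psi$ lies in $\cm$ and has the required properties.
\end{proof}

\begin{Prop}\label{raise}
For almost all $n$ there is a newform $f_n$ of parallel weight $2$, trivial central character and level $N\ell_nq_n$, ordinary above $p$ and with Galois representation $T_n$ over $\co$. There is also an $\co$-valued eigenfunction $\varphi_n$ of the same level, belonging to $f_n$, on the definite algebra attached to $\ell_n$. They satisfy:
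\begin{enumerate}
\item $T_n/\varpi^{n-d}\cong T/\varpi^{n-d}$ for a constant $d$,
\item $\lim\theta_\nu(\varphi_n)$ is a unit multiple of $\Theta_\nu$,
\item $\lim\ce(T_n\otimes\nu)=\ce(T\otimes\nu)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $t\in\hat E^\times$ be a uniformizer at one prime above $q_n$, and put $\psi_n=\psi_{\ell_n}+t\psi_{\ell_n}$. This function has Iwahori level at $q_n$. It is nonzero modulo $\varpi$ by Proposition \ref{ihara} and (\ref{adjacent}). Its two traces to maximal level at $q_n$ vanish, because $a_{q_n}\equiv-(\N q_n+1)\pmod{\varpi^n}$. Also $\theta_\nu(\psi_n)=(1+[t])\theta_\nu(\psi_{\ell_n})$, and $1+[t]$ is a unit. If $q_n=1$, put $\psi_n=\psi_{\ell_n}$.

Localize the $\co$-valued functions of this level at the maximal ideal of $\phi$, using all $T_v$ with $v\nmid N\ell_nq_n$. Let $\cm_n$ be the kernel of the two traces. The finite stabilizers in $B'^\times/F^\times$ have order prime to $p$, since $[F(\mu_p):F]>2$. So the natural pairings on functions are perfect, and the pair of traces is dual to a map which is injective modulo $\varpi$ by (\ref{adjacent}). The pair of traces is therefore surjective, and $\psi_n$ lifts to $\cm_n$.

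Let $\Hecke_n\subset\mathrm{End}(\cm_n)$ be the reduced local algebra generated by the $T_v$ with $v\notin\Sigma_n$. It acts on $\psi_n$ through a map $\lambda_n:\Hecke_n\to\co/\varpi^n$. By \cite{Ca2} there is a representation $\rho_n:G_n\to\GL_2(\Hecke_n)$, with cyclotomic determinant, whose traces generate $\Hecke_n$ and for which $\lambda_n\circ\rho_n=\rho$ modulo $\varpi^n$.

Every eigenform in $\cm_n$ is special at $\ell_n$ and $q_n$, with signs determined modulo $\varpi$. So the traces of Frobenius there are the constants $\N\ell_n+1$ and $-(\N q_n+1)$. Every eigenform is also ordinary at each $\p\mid p$, and the two characters of $I_\p$ are distinct modulo $\varpi$. Diagonalizing one element of $I_\p$ therefore puts $\rho_n|_{I_\p}$ in upper triangular form, with the cyclotomic character and $1$ on the diagonal.

Put $\Omega_n=\Omega_{\Hecke_n/\co}\otimes_{\lambda_n}\co/\varpi^n$. For $j\le n$, sending a derivation $\partial$ to the cocycle $(\partial\rho_n)\rho^{-1}$ embeds $\Hom(\Omega_n,\co/\varpi^j)$ in $H^1(G_n,\mathrm{End}^0(T)/\varpi^j)$. The case $j=1$ bounds the number of generators of $\Omega_n$. Suppose that its exponent tends to infinity. Surjections $\Omega_n\to\co/\varpi^{j(n)}$ with $j(n)\to\infty$ then give a class in the torsion-free module $H^1_m(\mathrm{End}^0(T))$ which is nonzero modulo $\varpi$. By the preceding paragraph it lies in $\mathrm{Sel}_m$, contradicting Lemma \ref{tangent}. So $\Omega_n$ has a constant length $d$ for almost all $n$.

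Lemma \ref{hensel} now gives $\varphi_n$, and the Jacquet--Langlands correspondence gives $f_n$, of level dividing $N\ell_nq_n$. Congruence of traces gives (a), by \cite{Ca2}. The isomorphism in (a) respects the ordinary filtrations, so the unit roots converge, and (b) follows.

For $v\nmid p$, the limit of the saturated submodules $T_n^{I_v}$ lies in $T^{I_v}$, and Swan conductors depend only on the residual representation. So for $v\mid N$ the conductor of $T_n$ is at least that of $T$ for almost all $n$. It follows that $f_n$ has level exactly $N\ell_nq_n$, and that $T_n^{I_v}$ converges to $T^{I_v}$. This gives (c).
\end{proof}

\subsection{Wan's divisibility}

The theorem we need is the following.

\begin{Thm}[Wan]\label{wan}
Let $F'$ be a totally real field of even degree in which $p\ge5$ is unramified. Let $E'/F'$ be a CM extension not contained in the narrow Hilbert class field of $F'$. Let $f$ be a newform over $F'$ of parallel weight $2$, trivial character and level $\mathfrak n$ prime to $p$, ordinary above $p$. Suppose that
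\begin{enumerate}
\item every prime of $F'$ dividing $p\mathfrak n$ or ramified over $\Q$ splits in $E'$,
\item $\bar\rho_f$ is absolutely irreducible on $G_{E'(\mu_p)}$ and has a minimal modular lift,
\item there is no prime $v$ with $\N v\equiv-1\pmod p$ at which $\bar\rho_f$ is absolutely irreducible on the decomposition group but not on inertia.
\end{enumerate}
Let $\Lambda'$ be the Iwasawa algebra, with sufficiently large coefficients, of the compositum of the cyclotomic and anticyclotomic extensions of $E'$. Let $\Sigma'$ be a finite set containing the primes dividing $p\mathfrak n\cdot\mathrm{disc}(E')$. Let $X'$ be the dual of Greenberg's Selmer group of $f$ over this tower, with no conditions at the primes of $\Sigma'$ not above $p$. Then $\ch(X')\subset\mathfrak L\Lambda'[1/p]$, where $\mathfrak L$ is the $\Sigma'$-imprimitive $p$-adic $L$-function.
\end{Thm}

This is the case $\mathfrak n^-=1$ of \cite[Theorem 3]{Wan1}, specialized from the Hida family to $f$; see \cite[\S\S2--3]{BCS} for the hypotheses and the specialization. The remaining conditions there, $p$-distinguishedness and an exclusion for $p=5$, hold because $p$ is unramified. The function $\mathfrak L$ is that of \cite[\S7.3]{Wan1}. After adjusting it by a unit and a nonzero constant, its value at an anticyclotomic character $\chi$ of finite order and conductor $\prod_{\p\mid p}\p^{j_\p}$, with all $j_\p\ge1$, is
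\begin{equation}\label{interp}
\chi(\mathfrak L)=\Omega_f^{-1}\prod_{\p\mid p}\big(\N\p/\alpha_\p(f)^2\big)^{j_\p}\cdot L^{\Sigma'}(f/E',\chi,1),
\end{equation}
where the period $\Omega_f$ is independent of $\chi$.

Form $\bV_{n,\nu}$ from $T_n$ as $\bV_\nu$ was formed from $T$. Let $Y_{n,\nu}$ be the second cohomology of the Selmer complex
\begin{equation}\label{complex}
\mathrm{Cone}\Big(\RG(G_n,\bV_{n,\nu})\to\bigoplus_{v\mid p}\RG(F_v,\bV_{n,\nu}^-)\oplus\bigoplus_{v\in\Sigma_n,\ v\nmid p}\RG(F_v,\bV_{n,\nu})\Big)[-1].
\end{equation}
By residual irreducibility the complex has no cohomology above degree two. So the formation of $Y_{n,\nu}$ commutes with change of coefficients.

\begin{Prop}\label{lower}
Put $\Xi_n=\prod_\nu\ce(T_n\otimes\nu)\,\theta_\nu(\varphi_n)\,\theta_\nu(\varphi_n)^\iota$. Then
$$\Fitt_\Lambda(Y_{n,1}\oplus Y_{n,\eta})\subset\Xi_n\Lambda[1/p].$$
\end{Prop}

\begin{proof}
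We apply Theorem \ref{wan} to the fields of Lemma \ref{aux}, the base change $f$ of $f_n$, and the primes above $\Sigma_n$. The extension $E'/F'$ ramifies above $v_0$. The primes above $\ell_n$ and $q_n$ split in it by the choice of $\sigma_1$ and $\sigma_2$, so (a) holds. In (b), irreducibility follows from hypothesis (3). A minimal modular lift exists by Gee's theorem \cite[\S3]{Gee} that modular lifts of weight two can be found on any prescribed components of the local deformation rings. Its hypotheses are the Taylor--Wiles condition and the existence of an ordinary lift not special above $p$, and $f$ is such a lift. A local representation as in (c) is induced from the unramified quadratic extension and becomes reducible over it. Since the primes dividing $N$ are inert in $F'$, none occurs over $F'$.

Let $Y'$ be the analogue of $Y_{n,\nu}$ over $E'$ with coefficients in $\Lambda'$. Greenberg's Selmer group equals its strict version: as the unit roots are not roots of unity, $\Fr-1$ is surjective on the inertia invariants of the discrete ordinary quotient. By duality $X'$ therefore embeds in $Y'$, and
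$$\Fitt(Y')\subset\ch(Y')\subset\mathfrak L\Lambda'[1/p].$$
Apart from extension of scalars, Shapiro's lemma gives $Y'\otimes_{\Lambda'}\Lambda=Y_{n,1}\oplus Y_{n,\eta}$. Fitting ideals commute with base change. So it remains to show that the image of $\mathfrak L$ generates $\Xi_n\Lambda[1/p]$.

Suppose first that $P$ contains all primes above $p$. Let $\chi$ be a character of $\Gamma$ of finite order and conductor $\prod\p^{j_\p}$, with all $j_\p\ge1$, and let $c$ be the conductor of $\nu\chi$. The terms of lower conductor contribute nothing to $\chi(\theta_\nu(\varphi_n))$. The translate $b_c\varphi_n$ is fixed by the units of an order whose discriminant is the level of $f_n$, and which meets $E$ in the order of conductor $c$. Its Petersson norm does not depend on $c$. The explicit Waldspurger formula \cite[Theorem 1.8]{CST} for this test vector reads
$$\chi\big(\theta_\nu(\varphi_n)\theta_\nu(\varphi_n)^\iota\big)=C_{n,\nu}\prod_{\p\mid p}\big(\N\p/\alpha_\p(f_n)^2\big)^{j_\p}\cdot L(f_n/E,\nu\chi,1),$$
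with $C_{n,\nu}\ne0$ independent of $\chi$.

Multiply over $\nu$ and compare with (\ref{interp}). Each $\p$ is inert in $F'$, which squares both $\N\p$ and $\alpha_\p$. The Euler factors removed above $\Sigma$ are interpolated by $\prod_\nu\ce(T_n\otimes\nu)$, up to a unit. Those above $\ell_n$ and $q_n$ are $1-\N\ell_n^2$ and $1+\N q_n[\Fr_w]^{-1}$ up to units, and so are units. The characters $\chi$ are Zariski dense, and the claim follows in this case.

For general $P$ we project from the full tower. By the norm relations, the theta element of the full tower maps to $\prod_{w\mid p,\,w\nmid P}(1-\alpha_w^{-1}[\Fr_w])\cdot\theta_\nu(\varphi_n)$. Together with their images under $\iota$, these are the remaining factors of $\ce(T_n\otimes\nu)$.
\end{proof}

\subsection{Proof of the main conjecture}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\gq$ be a height-one prime. By Proposition \ref{mu}, $\kappa_\nu\ne0$, so Theorem \ref{upper} applies with $m=\emptyset$. It proves (a), and shows that
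$$\delta_\nu(\gq)=2\ind\kappa_\nu-x_\nu\ge0,$$
where $x_\nu$ is the length $x(\emptyset)$ for $\bV_\nu$. For $\gq=\varpi\Lambda$, Proposition \ref{mu} gives $\ind\kappa_\nu=0$, so $x_\nu=0$. This proves (c). It remains to show that $\delta_1(\gq)=0$ for $\gq\ne\varpi\Lambda$.

Since $f_n$ is special at $\ell_n$, the $G_{E_{\ell_n}}$-module $T_n\otimes\nu$ is a nonsplit extension of $\co$ by $\co(1)$, and its first cohomology is finite. Let $u_n\in H^1(E_{\ell_n},T_n\otimes\nu)$ be the image of the Kummer class of a uniformizer. Let $Z_{n,\nu}$ be the quotient of $Y_{n,\nu}$ by the image of $\Lambda u_n$. As $u_n$ is killed by a power of $p$, Proposition \ref{lower} holds with $Z$ in place of $Y$.

By Proposition \ref{raise}, the limit $\Xi$ of the $\Xi_n$ is a unit multiple of $\prod_\nu\ce(T\otimes\nu)\Theta_\nu\Theta_\nu^\iota$, which is nonzero. Let $\varpi^\mu$ exactly divide $\Xi$. For almost all $n$ we have $\varpi^{\mu+1}\nmid\Xi_n$, and unique factorization gives
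\begin{equation}\label{fitt}
\varpi^\mu\Fitt(Z_{n,1}\oplus Z_{n,\eta})\subset\Xi_n\Lambda.
\end{equation}

We take limits of the complexes (\ref{complex}) and the classes $u_n$ as in Section \ref{limits}. By Proposition \ref{raise}(a), the limits of the global and local complexes are those already attached to $\bV_\nu$. The prime $q_n$ can be omitted, since at primes above it Frobenius has no eigenvalue $1$ on $T/\varpi$ or on $T(-1)/\varpi$. The limit $u$ of the $u_n$ is ramified modulo $\varpi$, so $H^1_\ell(\bV_\nu)=H^1_{\ell,\unr}\oplus\Lambda u$.

The presentation matrices of the $Z_{n,\nu}$ thus converge to a presentation of a module $Z_\nu$ lying in an exact sequence
\begin{equation}\label{Z}
\Lambda u\oplus\bigoplus_{v\mid p}H^1_v(\bV_\nu^+)\to H^2_{c,\ell}(\bV_\nu)\to Z_\nu\to\bigoplus_{v\mid p}H^2_v(\bV_\nu^+).
\end{equation}
Taking limits of minors in (\ref{fitt}) and using the compactness of $\Lambda$, we get
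\begin{equation}\label{fittlim}
\varpi^\mu\Fitt(Z_1\oplus Z_\eta)\subset\Xi\Lambda.
\end{equation}

Now localize at $\gq\ne\varpi\Lambda$. Write $H(\emptyset)=Re$ and $a=\ind(\loc_\ell e)$, so that $\ord_\gq\Theta_\nu=a+\ind\kappa_\nu$. The target of $\partial$ in (\ref{PT}) is free of rank one. Lemma \ref{length} therefore shows that $\partial=0$, that $H^\ell(\emptyset)=Re$, and that $X^\ell(\emptyset)$ has length $x_\nu+a$.

The quotient of $H^2_{c,\ell}(\bV_\nu)\otimes R$ by the images of $u$ and of the $\cl_v$ with $v\in\Sigma$ is an extension of $X^\ell(\emptyset)$ by $(H^1_\ell\otimes R)/(Ru+R\loc_\ell e)$. So it has length
$$x_\nu+2a=2\ord_\gq\Theta_\nu-\delta_\nu(\gq).$$
By (\ref{Z}) and Lemma \ref{local},
$$\len(Z_\nu\otimes R)\le2\ord_\gq\Theta_\nu-\delta_\nu(\gq)+\ord_\gq\ce(T\otimes\nu).$$
Comparing with (\ref{fittlim}) and cancelling the Euler factors, we find
$$\sum_\nu\delta_\nu(\gq)\le\sum_\nu\big(\ord_\gq\Theta_\nu-\ord_{\gq^\iota}\Theta_\nu\big).$$
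Add the same inequality for $\gq^\iota$. The right sides cancel, and the four terms on the left are nonnegative. All four vanish, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $I$ be the augmentation ideal, so that $\Lambda_I$ is a regular local ring with residue field $\Phi$. For $w\mid p$ the cohomology of $V^+$ over $E_w$ is concentrated in degree one. So the image of $\cl_w$ in $H^1(E_w,V)$ spans a space containing the image of $H^1(E_w,V^+)$, which is $H^1_f(E_w,V)$. For $w\nmid p$ we have $H^1(E_w,V)=0$. By Section \ref{limits}(b), $\Hom_\Lambda(X,\Phi)$ is therefore contained in $H^1_f(E,V)$, which has dimension one by hypothesis.

So $X_I$ is cyclic of rank one, and hence free. By Theorem \ref{A}, the map $X_I\to\Lambda_I$ defined by $\kappa$ is an isomorphism at every height-one prime. It is therefore an isomorphism, and the image of $\kappa$ in $H^1(E,V)$ is nonzero. By the norm relations this image is a multiple of the Kummer class of $\mathrm{Norm}_{E[1]/E}\,y(1)$. That point thus has infinite order. By the Gross--Zagier formula \cite[Theorem 1.5]{CST} its height is a nonzero multiple of $L'(\phi/E,1)$, and the root number is $-1$.
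\end{proof}

\end{document}
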